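\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\def\eps{\varepsilon}
\def\RR{\mathbb{R}}
\def\LL{\mathbb{L}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title{Pearling Bifurcations in the Vacuum Einstein Equations:\\ Existence of Non-uniform Black Strings and Branes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The static vacuum Einstein equations admit uniform black branes, the products of a Schwarzschild black hole with a closed Ricci-flat internal space. Non-uniform black strings, whose horizon radius varies along an internal circle, were predicted in 2001 and have since been studied by formal expansions and numerically. We prove that they exist in every spacetime dimension at least five. More generally, we treat every stable and integrable internal space, a class that contains all known closed Ricci-flat manifolds. For each positive Laplace-Beltrami eigenvalue of the internal space, of any multiplicity, non-uniform black branes bifurcate from the uniform ones. The bifurcation radius depends on the internal geometry only through this eigenvalue.
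\end{abstract}

\section{Introduction}

The classification of static black holes began with the theorem of Israel \cite{Is}, which was carried to higher dimensions in \cite{GIS}. An asymptotically flat, static vacuum black hole with a non-degenerate horizon must be a Schwarzschild-Tangherlini solution. In spacetime dimension $n+2\geq4$, with imaginary time and unit horizon radius, this solution is the complete Ricci-flat metric
\begin{equation}\label{e:Schw}
g_M=f\,d\tau^2+f^{-1}dr^2+r^2g_{S^n},\qquad f=1-r^{1-n},
\end{equation}
on $M=\RR^2\times S^n$. Here $r\geq1$, the angle $\tau$ has period $4\pi/(n-1)$, and the group $G=O(2)\times O(n+1)$ acts by isometries.

In Kaluza-Klein theory the far field is the product of flat space with a closed, connected, Ricci-flat manifold $(K,\gamma)$ of positive dimension. The simplest black holes with this far field are the \emph{uniform black branes}
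\begin{equation}\label{e:brane}
g_\eps=\eps^2g_M+\gamma\qquad\text{on }N=M\times K,
\end{equation}
where $\eps>0$ is the horizon radius. They are called black strings when $K$ is a circle.

More generally, let $g$ be a smooth $G$-invariant Ricci-flat metric on $N$ with $g-g_\eps\to0$ at infinity. By invariance $g=V^2\eps^2d\tau^2+g_\Sigma$, where $g_\Sigma$ is a metric on $\Sigma=[0,\infty)\times S^n\times K$ and $V\to1$ at infinity. The equation $\Ric(g)=0$ becomes
\[
\Delta_\Sigma V=0,\qquad V\Ric(g_\Sigma)=\nabla_\Sigma^2V,
\]
which says that $-V^2dt^2+g_\Sigma$ is a static vacuum spacetime. Smoothness of $g$ along $\cH=\{r=1\}=S^n\times K$ gives $V=0$ and $|\nabla V|=(n-1)/(2\eps)$ there. Thus $g$ describes a static black hole with a non-degenerate horizon $\cH$. Its far field, horizon topology and surface gravity agree with those of $g_\eps$. The horizon of a uniform brane has constant scalar curvature, so we call $g$ \emph{non-uniform} if the scalar curvature of $\cH$ is not constant.

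Gregory and Laflamme \cite{GL} discovered that thin black strings are unstable, in a manner that resembles the beading of a liquid jet \cite{CD}. Horowitz and Maeda \cite{HM} then conjectured that non-uniform black strings exist. Gubser \cite{Gu} computed the first terms of a formal branch that leaves the uniform string at the onset of instability, and Wiseman \cite{Wi} followed such a branch numerically. These solutions have become a standard part of the Kaluza-Klein phase diagram. Their dependence on the dimension was studied in \cite{So}, expansions in large dimension are given in \cite{ELMST}, and analogues over two-dimensional tori were computed in \cite{DSW}. The rigorous results concern the linearized equations. Hollands and Wald \cite{HW} found perturbations of negative canonical energy, and Collingbourne \cite{Co} constructed exponentially growing modes for the five-dimensional string. To our knowledge, existence of a non-uniform solution of the nonlinear equations has not been proved in any dimension or for any internal space. We give such a proof here.

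Our approach is modeled on the analysis of pearling in amphiphilic bilayers by Kraitzman and Promislow \cite{KP}. In their problem an operator attached to the cross-section of a thin structure has a single eigenvalue of unfavorable sign, and the Laplace-Beltrami operator of the underlying manifold can cancel it. The critical modes are then products of one cross-sectional ground state with Laplace-Beltrami eigenfunctions. After the remaining modes are eliminated, one is left with a matrix whose leading part does not depend on the shape of the manifold. The Einstein equations have the same structure. In harmonic gauge their linearization about $g_\eps$ is the Lichnerowicz Laplacian, which splits as
\begin{equation}\label{e:LL}
\LL_\eps=\eps^{-2}L_M+L_K .
\end{equation}
We show that on $G$-invariant tensors the cross-sectional operator $L_M$ has exactly one negative eigenvalue $-\lambda_n$. It is simple, with normalized eigentensor $\psi$, and
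\begin{equation}\label{e:lam}
\frac{(n-1)(2n+3)}{2(n+3)}\leq\lambda_n<n-1.
\end{equation}
For $n=2$ this is the negative mode of Gross, Perry and Yaffe \cite{GPY}, whose relation to the Gregory-Laflamme threshold is explained in \cite{Re}. If $-\Delta_\gamma\Theta=\beta\Theta$, then
\begin{equation}\label{e:tensor}
\LL_\eps(\Theta\psi)=\left(\beta-\eps^{-2}\lambda_n\right)\Theta\psi .
\end{equation}
We call the tensors $\Theta\psi$ the \emph{pearling modes}.

Our first result says that every zero of a pearling eigenvalue produces exact solutions. It requires $K$ to be admissible in the sense of Definition~\ref{d:adm}. Flat manifolds, K3 surfaces, Calabi-Yau manifolds, and all other known closed Ricci-flat manifolds are admissible. A fuller statement is given in Theorem~\ref{t:full}.

\begin{theo}\label{t:brane}
Let $n\geq2$ and let $(K,\gamma)$ be admissible. Let $\beta>0$ be any eigenvalue of $-\Delta_\gamma$, and set $\eps_*=\sqrt{\lambda_n/\beta}$. For every sufficiently small $\rho>0$ there are a radius $\eps=\eps_*+O(\rho)$, an $L^2$-normalized eigenfunction $\Theta$ with eigenvalue $\beta$, and a smooth, complete, $G$-invariant Ricci-flat metric
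\[
g=g_\eps+\rho\,\Theta\psi+O(\rho^2r^{1-n})
\]
on $M\times K$ which is non-uniform. In particular, static vacuum black holes with internal space $K$ are not determined by their far field, horizon topology and surface gravity.
\end{theo}

For a circle the solutions form a smooth curve. This is the branch sought in \cite{Gu} for $n=2$ and in \cite{Wi} for $n=3$.

\begin{theo}\label{t:string}
Let $n\geq2$ and $K=\RR/L\mathbb{Z}$, with coordinate $y$. For $|\rho|$ small there is a smooth curve of complete, $G$-invariant Ricci-flat metrics
\[
g(\rho)=g_{\eps(\rho)}+\rho\sqrt{2/L}\,\cos(2\pi y/L)\,\psi+O(\rho^2r^{1-n}),\qquad
\eps(\rho)=\frac{L\sqrt{\lambda_n}}{2\pi}+O(\rho^2),
\]
which are non-uniform for $\rho\neq0$. Hence non-uniform black strings exist in every spacetime dimension $n+3\geq5$.
\end{theo}

We take the strategy from \cite{KP}, but none of its estimates, and three new difficulties arise. First, the essential spectrum of $\LL_\eps$ reaches zero, so the complement of the pearling modes is not coercive. Second, the moduli of $K$ decay only like $r^{1-n}$. When $K$ is curved and $n$ is small, their squares decay too slowly to be treated as errors. This affects the case of most physical interest, a four-dimensional black hole times a Calabi-Yau threefold. We resolve it by a nonlinear change of unknown and a cancellation in the action. Third, $\beta$ may have even multiplicity while $K$ has no symmetry. We therefore fix the gauge in a way that keeps the equations variational.

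Several other ingredients have earlier sources. The scalar equation \eqref{e:master} appears in \cite{Ko}. Harmonic gauge was used to compute static black holes in \cite{HKW}, and a maximum principle was used to remove the gauge term in \cite{FLW}. Our last step is a version of the variational bifurcation argument of B\"ohme \cite{Bo} and Marino \cite{Ma}. Bifurcation from product metrics in the scalar Yamabe problem is treated in \cite{LPZ}.

Section~\ref{s:coord} sets up the coordinates, the admissible internal spaces and the gauged equations. Section~\ref{s:lin} determines the kernel of $\LL_\eps$ and proves that $\LL_\eps$ is Fredholm. Section~\ref{s:nonlin} constructs the non-uniform solutions.

\section{Local coordinates and the dressing of the internal space}\label{s:coord}

We write $\Delta=\tr\nabla^2$ on functions and identify vector fields with one-forms. For a symmetric two-tensor $h$ on a Ricci-flat manifold with metric $\bar g$ we set
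\[
\widehat h=h-\tfrac12(\tr h)\bar g,\qquad \cB h=\dv\widehat h,\qquad \Delta_Lh=\nabla^*\nabla h-2\mathring Rh .
\]
Here $(\dv h)_b=\nabla^ah_{ab}$, and $\mathring R$ is the usual action of the curvature tensor, with the sign for which $\mathring R\bar g=\Ric$. We use the standard identities (see \cite{Be})
\begin{equation}\label{e:ids}
\begin{aligned}
\tr\Delta_Lh&=-\Delta\tr h, & \dv\Delta_Lh&=\nabla^*\nabla\dv h,\\
\cB\cL_\zeta\bar g&=-\nabla^*\nabla\zeta, & 2\,D\!\Ric(h)&=\Delta_Lh+\cL_{\cB h}\bar g,
\end{aligned}
\end{equation}
in which $\cL$ is the Lie derivative.

\subsection{Coordinates on the cross-section}

Let $s$ be the distance in $M$ to $\{r=1\}$, and let a prime denote $d/ds=\sqrt f\,d/dr$. The principal curvatures and the mean curvature of the level sets of $s$ are
\[
A=\frac{f_r}{2\sqrt f},\qquad B=\frac{\sqrt f}{r},\qquad H=A+nB=\frac{(\sqrt f\,r^n)'}{\sqrt f\,r^n}.
\]
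They satisfy $2AB=(n-1)r^{-n-1}$ and
\begin{equation}\label{e:AB}
A'=-AH,\qquad B'=AB-B^2,\qquad H'=-A^2-nB^2,\qquad B'+HB=\kappa:=\frac{n-1}{r^2}.
\end{equation}
On radial functions $\Delta u=u''+Hu'$. In particular
\begin{equation}\label{e:power}
-\Delta r^{-\delta}=\delta(n-1-\delta)\,r^{-\delta-2}+\delta^2r^{-\delta-n-1}.
\end{equation}

A $G$-invariant one-form on $M$ is a radial multiple of $ds$. A $G$-invariant symmetric two-tensor has the form
\[
h=h_0\,ds^2+h_1f\,d\tau^2+h_2\,r^2g_{S^n}
\]
with radial coefficients, and
\begin{equation}\label{e:trdiv}
\tr h=h_0+h_1+nh_2,\qquad \dv h=\left(h_0'+Hh_0-Ah_1-nBh_2\right)ds .
\end{equation}
The $(s,\tau)$-plane has sectional curvature $nAB$. A plane spanned by $\partial_s$ or $\partial_\tau$ and a spherical direction has curvature $-AB$. The full curvature tensor and its derivatives are $O(r^{-n-1})$. Also
\[
|\nabla h|^2=h_0'^2+h_1'^2+nh_2'^2+2A^2(h_0-h_1)^2+2nB^2(h_0-h_2)^2 .
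\]
It follows that the Lichnerowicz Laplacian $L_M$ of $g_M$ acts by
\begin{equation}\label{e:LM}
\begin{aligned}
(L_Mh)_0&=-\Delta h_0+2AH(h_0-h_1)-2nB'(h_0-h_2),\\
(L_Mh)_1&=-\Delta h_1+2AH(h_1-h_0)-2nAB(h_1-h_2),\\
(L_Mh)_2&=-\Delta h_2-2B'(h_2-h_0)-2AB(h_2-h_1).
\end{aligned}
\end{equation}

\subsection{Admissible internal spaces and their dressings}

\begin{definition}\label{d:adm}
Let $(K,\gamma)$ be a closed, connected, Ricci-flat manifold, and let $Z$ be the kernel of its Lichnerowicz Laplacian on symmetric two-tensors. We call $(K,\gamma)$ \textbf{admissible} if it has the following two properties.
\begin{enumerate}
\item[(i)] Stability: the Lichnerowicz Laplacian is non-negative.
\item[(ii)] Integrability: for $k$ near $0$ in $Z$ there is a smooth family of Ricci-flat metrics $\gamma_k=\gamma+k+O(|k|^2)$.
\end{enumerate}
\end{definition}

If $\gamma$ is flat then $Z$ consists of the parallel tensors, and both conditions hold with $\gamma_k=\gamma+k$. We always make this choice in the flat case. If the universal cover of $K$ carries a non-zero parallel spinor, then (i) is proved in \cite{DWW} and (ii) in \cite{AKWW}. Every known closed Ricci-flat manifold is of this type. These two results serve only to supply examples.

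\begin{lemma}\label{l:moduli}
If $K$ is admissible, then $\gamma_k$ can be chosen so that $\cB_\gamma\gamma_k=0$ and every $\gamma$-parallel one-form is $\gamma_k$-parallel.
\end{lemma}

\begin{proof}
On a closed Ricci-flat manifold, Bochner's theorem shows that Killing fields and harmonic one-forms are parallel. Both spaces therefore have dimension $b_1(K)$. Let $\cV$ be the space of $\gamma$-parallel fields. The range of $\cB_\gamma$ consists of divergences, so it is $L^2$-orthogonal to $\cV$. For $k\in Z$ the field $\cB_\gamma k$ is parallel by \eqref{e:ids}, and hence zero.

Consider the smooth map $(k,\zeta)\mapsto\cB_\gamma\big((\exp\zeta)^*\gamma_k\big)$ from a neighborhood of the origin in $Z\times(C^{2,\alpha}\cap\cV^\perp)$ to $C^{0,\alpha}\cap\cV^\perp$. Its derivative at the origin is $(k,\zeta)\mapsto-\nabla^*\nabla\zeta$. By the implicit function theorem it has a zero $\zeta(k)=O(|k|^2)$, which is jointly smooth by elliptic regularity. Replacing $\gamma_k$ by $(\exp\zeta(k))^*\gamma_k$ gives the first assertion.

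For small $k$ the operator $\zeta\mapsto\cB_\gamma\cL_\zeta\gamma_k$ is injective on $\cV^\perp$. It vanishes on $\cV$, because there $\cB_\gamma\cL_\zeta\gamma_k=\cL_\zeta\cB_\gamma\gamma_k=0$. Its kernel is therefore $\cV$. This kernel contains the Killing fields of $\gamma_k$, so by dimension these are exactly the elements of $\cV$. For $\zeta\in\cV$ the form $\omega=\gamma_k(\zeta,\cdot)$ is thus $\gamma_k$-parallel, and in particular closed. Moreover
\[
\dv_\gamma\omega=(\cB_\gamma\gamma_k)(\zeta)+\tfrac12\zeta(\tr_\gamma\gamma_k)=0 .
\]
So $\omega$ is $\gamma$-harmonic and hence $\gamma$-parallel. By dimension, every $\gamma$-parallel one-form arises in this way.
\end{proof}

We fix such a family. The Levi-Civita connection $\nabla=(\nabla_M,\nabla_K)$ of $g_\eps$ does not depend on $\eps$. Symmetric two-tensors on $N$ decompose according to
\begin{equation}\label{e:split}
S^2T^*N=S^2T^*M\oplus(T^*M\otimes T^*K)\oplus S^2T^*K .
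\end{equation}
The Lichnerowicz Laplacian of $g_\eps$ preserves the three summands. It is given by \eqref{e:LL} with
\[
L_M=\nabla_M^*\nabla_M-2\mathring R_M,\qquad L_K=\nabla_K^*\nabla_K-2\mathring R_K,
\]
where $\mathring R_M$ acts only on the first summand and $\mathring R_K$ only on the third. On the fiber $\{x\}\times K$ the operator $L_K$ is non-negative, with finite-dimensional kernel
\[
\cZ_x=S^2T_x^*M\oplus(T_x^*M\otimes\cV)\oplus Z .
\]
Let $\Pi$ be the fiberwise $L^2$-projection onto $\cZ_x$. It does not depend on $\eps$, and it commutes with $\nabla_M$, $L_M$ and $L_K$. Elements of $\cZ_x$ have constant trace, and $g_\eps\in\cZ_x$. So the symmetric, invertible map $h\mapsto\widehat h$ preserves $\cZ_x$ and also commutes with $\Pi$.

Fix $\alpha\in(0,1)$. Let $C^j_\sigma$ be the space of $G$-invariant tensor fields on $N$ for which the norm
\[
\|h\|_{j,\sigma}=\sup_{x\in M}r(x)^\sigma\|h\|_{C^{j,\alpha}(B_1(x)\times K)}
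\]
is finite. Norms are measured with $g_1=g_M+\gamma$, which has bounded geometry. Set $\nu=n+\frac32$, and note that $2n>\nu$. We use the following Banach spaces of symmetric two-tensors, each with the sum of the norms that appear in its definition:
\begin{align*}
X_0&=\{u\in C^2_{n-1}:\ \Pi u=u,\ \ \nabla_Mu\in C^1_n,\ \ \nabla_M^2u\in C^0_{n+1},\ \ \nabla_M^*\nabla_Mu\in C^0_\nu\},\\
X_\perp&=\{w\in C^2_{n+1}:\ \Pi w=0\},\qquad X=X_0\oplus X_\perp,\\
Y&=\{F\in C^0_{n+1}:\ \Pi F\in C^0_\nu\}.
\end{align*}

\begin{definition}
For small $v\in X$, let $k:M\to Z$ be the third component of $\Pi v$ in \eqref{e:split}. The \textbf{dressing} of $v$ is the tensor
\[
\cD(v)=v+(\gamma_k-\gamma-k).
\]
\end{definition}

The dressing replaces the infinitesimal deformation $k(x)$ of each fiber by an exact Ricci-flat deformation. It is the identity when $K$ is flat. In general it is a smooth map
\begin{equation}\label{e:D}
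\cD:X\to\{h\in C^2_{n-1}:\ \nabla_Mh\in C^1_n\},\qquad \cD(v)=v+O(\|v\|_X^2),
\end{equation}
defined near the origin.

\subsection{The gauged Einstein equations}

Let $g=g_\eps+h$ with $h$ small. Let $\cG^{ab}$ be the contravariant Einstein tensor of $g$, multiplied by $dv_g/dv_{g_\eps}$. All further operations, including the lowering of its indices, refer to $g_\eps$. We define $\cE=\cE(\eps,h)$ by
\begin{equation}\label{e:E}
\widehat\cE=2\cG-\widehat{\cL_{\cB h}g_\eps}.
\end{equation}
Under compactly supported variations, $\widehat\cE$ is the Euler-Lagrange expression of the action
\begin{equation}\label{e:action}
-2\int\Scal_g\,dv_g+\int|\cB h|^2\,dv_{g_\eps}.
\end{equation}
By \eqref{e:ids} the linearization of $\cE$ at $h=0$ is $\LL_\eps$. Let $\Gamma=\nabla^g-\nabla$, which has the form $g^{-1}*\nabla h$. Since $g_\eps$ is Ricci-flat, $\Ric(g)$ is a sum of contractions of $\nabla\Gamma$ and $\Gamma\otimes\Gamma$. Hence
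\begin{equation}\label{e:form}
\cE(\eps,h)=\mathsf a(\eps,h)[\nabla^2h]+\mathsf b(\eps,h)[\nabla h,\nabla h],\qquad \mathsf a(\eps,0)[\nabla^2h]=\LL_\eps h .
\end{equation}
Square brackets denote linear or bilinear dependence. In a product orthonormal frame for $g_1$, the coefficients $\mathsf a$ and $\mathsf b$ are smooth functions of $(\eps,h)$ that depend only on the dimensions of the two factors. We shall solve
\[
\cF(\eps,v):=\cE(\eps,\cD(v))=0 .
\]
From now on $\eps$ ranges over a compact subinterval of $(0,\infty)$.

\begin{lemma}\label{l:gauge}
If $v\in X$ is sufficiently small and $\cF(\eps,v)=0$, then $g=g_\eps+\cD(v)$ is smooth, complete and Ricci-flat, and $\cB\cD(v)=0$.
\end{lemma}

\begin{proof}
Put $h=\cD(v)$. The metric $g$ is uniformly equivalent to $g_\eps$, so it is complete. The system \eqref{e:form} is elliptic for small $h$, so $h$ is smooth. Let $\xi=\cB h$. The Bianchi identity for $g$ reads $\nabla_a\cG^{ab}+\Gamma^b_{ac}\cG^{ac}=0$. Substituting $2\cG=\widehat{\cL_\xi g_\eps}$ and using \eqref{e:ids} and \eqref{e:D}, we obtain
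\[
|\nabla^*\nabla\xi|\leq C|\nabla h||\nabla\xi|\leq C\|v\|_X\,r^{-1}|\nabla\xi| ,
\]
where norms and Laplacians refer to $g_\eps$. By Young's inequality,
\begin{equation}\label{e:xi}
\Delta|\xi|^2=2|\nabla\xi|^2-2\langle\xi,\nabla^*\nabla\xi\rangle\geq-C\|v\|_X^2\,r^{-2}|\xi|^2 .
\end{equation}
Suppose that $\xi\not\equiv0$. Since $\xi=O(r^{-1})$, the function $r^{1/2}|\xi|^2$ attains a maximum $c>0$. At that point $|\xi|^2-cr^{-1/2}$ attains its maximum value $0$. Then \eqref{e:power} gives
\[
\Delta|\xi|^2\leq c\,\Delta r^{-1/2}\leq-\tfrac14\eps^{-2}r^{-2}|\xi|^2
\]
there, which contradicts \eqref{e:xi} for small $v$. So $\xi=0$, and therefore $\cG=0$.
\end{proof}

\section{Pearling eigenvalues of uniform black branes}\label{s:lin}

\subsection{Eigenvalues of the cross-sectional operator $L_M$}

\begin{prop}\label{p:profile}
There are a number $\lambda_n$ satisfying \eqref{e:lam} and a smooth $G$-invariant symmetric two-tensor $\psi$ on $M$ with the following properties.
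\begin{enumerate}
\item[(a)] We have $L_M\psi=-\lambda_n\psi$, $\tr\psi=0$ and $\|\psi\|_{L^2(M)}=1$. The tensor $\psi$ and its derivatives decay exponentially, and $c_n:=\psi_2|_{r=1}>0$.
\item[(b)] Let $\lambda\geq0$, and let $h\not\equiv0$ be a $G$-invariant symmetric two-tensor with $L_Mh=-\lambda h$ and $h\to0$ at infinity. Then $\lambda=\lambda_n$ and $h\in\RR\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Existence.} The curvature of $M$ tends to zero at infinity. So $L_M$, acting on invariant tensors in $L^2$, is a relatively compact perturbation of $\nabla^*\nabla\geq0$, and its negative spectrum consists of eigenvalues. Take the test tensor $(h_0,h_1,h_2)=(1,1,-2/n)\,r^{-n-1}$. The volume element is proportional to $r^ndr$. By \eqref{e:LM} the Rayleigh quotient equals
\[
(n+1)\int_1^\infty\left[(n+1)^2B^2+(n+2)(B^2-2AB)\right]r^{-n-2}\,dr .
\]
We have
\[
\int_1^\infty B^2r^{-n-2}dr=\frac{n-1}{2(n+1)(n+3)},\qquad \int_1^\infty2AB\,r^{-n-2}dr=\frac{n-1}{2(n+1)} .
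\]
The quotient is therefore $-(n-1)(2n+3)/(2n+6)$. Hence there is a normalized eigentensor $\psi$ whose eigenvalue $-\lambda_n$ obeys the first inequality in \eqref{e:lam}. Local elliptic estimates show that $\psi\to0$ at infinity.

\emph{Reduction to a scalar equation.} Let $h$ and $\lambda$ be as in (b). By elliptic estimates all derivatives of $h$ tend to zero. By \eqref{e:ids} the functions $(\tr h)^2$ and $|\dv h|^2$ are subharmonic, so they vanish. Then \eqref{e:trdiv} gives
\begin{equation}\label{e:TT}
h_1=-h_0-nh_2,\qquad h_0'=-(H+A)h_0-n(A-B)h_2 .
\end{equation}
If $\lambda>0$, then $\Delta|h|^2\geq\lambda|h|^2$ for large $r$. Comparison with $e^{-cr}$, for small $c>0$, shows that $h$ decays exponentially, and so do its derivatives.

Introduce the smooth functions
\[
q=\frac AH=\frac{n-1}{2nr^{n-1}-(n+1)},\qquad p=\frac BH=\frac{1-q}{n}.
\]
From \eqref{e:AB} we find $p'=A\kappa/H^2$, and then $p''/p'=-H-2B-2H'/H$. It follows that
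\begin{equation}\label{e:p}
Hp'=q\kappa,\qquad \Delta p=2Ap'\,\frac{A-B}{H}=2Ap'\,\big(1-(n+1)p\big).
\end{equation}
Set $\phi=h_2+ph_0$. This function is smooth on $M$, because $fh_0=h(\nabla r,\nabla r)$ and $p/f$ are smooth. The first and third lines of \eqref{e:LM} give
\[
(\Delta-\lambda)h_2+p\,(\Delta-\lambda)h_0=2(qB'+AB)(h_0-h_2)=2Hp'(h_0-h_2).
\]
Using \eqref{e:TT} and then \eqref{e:p}, we obtain
\begin{align*}
(\Delta-\lambda)\phi&=2Hp'(h_0-h_2)+2p'h_0'+h_0\Delta p\\
&=-2Ap'\big(h_0+(n+1)h_2\big)+h_0\Delta p=-2(n+1)Ap'\,\phi .
\end{align*}
That is,
\begin{equation}\label{e:master}
(\Delta+W)\phi=\lambda\phi,\qquad W=2(n+1)Ap'=2(n+1)\kappa q^2 .
\end{equation}

The linear map $h\mapsto\phi$ is injective. Indeed, if $\phi=0$ then $h_2=-ph_0$ and $h_1=-qh_0$, so the equation $\dv h=0$ becomes $h_0'=-(H+qA+npB)h_0$. Then $(\sqrt f\,r^nh_0)^2$ is non-increasing in $s$. It vanishes at $s=0$, so $h=0$.

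\emph{Oscillation.} For two smooth radial solutions $\phi,\tilde\phi$ of \eqref{e:master} with the same $\lambda$, the Wronskian $\sqrt f\,r^n(\tilde\phi\phi'-\phi\tilde\phi')$ is constant and vanishes at $s=0$. So the two solutions are proportional. By \eqref{e:p}, the function
\[
\phi_*=1-(n+1)p
\]
solves \eqref{e:master} with $\lambda=0$. It decreases strictly from $1$ to $-1/n$. In particular it does not tend to zero, which excludes $\lambda=0$ in (b).

Now let $\lambda>0$, and suppose that $\phi(s_0)=0$ for some $s_0>0$. Since $\phi_*$ has only one zero, it does not vanish on one of the intervals $(0,s_0)$ and $(s_0,\infty)$. Choose a nodal interval $(s_1,s_2)$ of $\phi$ inside that interval. After changing signs, we may assume that $\phi$ and $\phi_*$ are positive on $(s_1,s_2)$. The function $\sqrt f\,r^n(\phi_*\phi'-\phi\phi_*')$ has derivative $\lambda\sqrt f\,r^n\phi\phi_*>0$ there. But it is non-negative at $s_1$ and non-positive at $s_2$, also when $s_1=0$ or $s_2=\infty$. This is a contradiction.

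So $\phi$ has one sign, and by the strong maximum principle it vanishes nowhere on $M$. Exponentially decaying solutions of \eqref{e:master} with different values of $\lambda$ are orthogonal, so they cannot both have one sign. Together with the injectivity of $h\mapsto\phi$, this proves (b). We choose the sign of $\psi$ so that its function $\phi$ is positive. Since $p=0$ at $r=1$, we get $c_n=\phi|_{r=1}>0$.

\emph{The upper bound.} From \eqref{e:AB} and \eqref{e:p} we have
\[
(\Delta+W)q=2\kappa q^2,\qquad 2q'(r^{-1})'=2\kappa q(1-q)\,r^{-1},\qquad \Delta r^{-1}=(B^2-\kappa)\,r^{-1}.
\]
Hence $\chi=q/r>0$ satisfies $(\Delta+W)\chi=(\kappa+B^2)\chi$. For $r>1$ we have $f\leq(n-1)(r-1)$, so $\kappa+B^2=(n-1+f)/r^2<n-1$. Pairing with $\phi$ gives
\[
\lambda_n\int_M\phi\chi=\int_M(\kappa+B^2)\phi\chi<(n-1)\int_M\phi\chi .\qedhere
\]
\end{proof}

\subsection{Bounds on the far-field operator}

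We first omit the curvature of $M$, which will be a compact perturbation.

\begin{lemma}\label{l:iso}
For every $\eps>0$ the operator $\mathbb{A}_\eps=\eps^{-2}\nabla_M^*\nabla_M+L_K$ is an isomorphism from $X$ to $Y$.
\end{lemma}

\begin{proof}
The operator is bounded by the definition of the spaces. Write $[h](x)$ for the $L^2$ norm of $h$ over $\{x\}\times K$. Suppose that $\mathbb{A}_\eps h=F$. Computing $\Delta_M[h]^2$ and using $|\nabla[h]|\leq[\nabla_Mh]$, we obtain
\begin{equation}\label{e:kato}
-\Delta_M[h]+\eps^2\mu\,[h]\leq\eps^2[F]\qquad\text{wherever }[h]>0 .
\end{equation}
This always holds with $\mu=0$. If $\Pi h=0$, it holds with $\mu$ equal to the least positive eigenvalue of $L_K$. Injectivity follows from the maximum principle.

For surjectivity we treat the cases $\Pi F=0$ and $\Pi F=F$ separately. Since $L_K\geq0$, the Dirichlet problem $\mathbb{A}_\eps h_R=F$ on $\{r\leq R\}\times K$, with zero boundary values, has a unique solution. By uniqueness $h_R$ is $G$-invariant, and it satisfies $\Pi h_R=0$ or $\Pi h_R=h_R$ respectively.

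Suppose that $\Pi F=0$. Put $b=(r+r_0)^{-n-1}$. Since $|\nabla r|$ and $\Delta r$ are bounded, we have $|\Delta b|\leq\frac12\eps^2\mu b$ for a large fixed $r_0$. Comparison in \eqref{e:kato} gives $[h_R]\leq C\|F\|_Y\,r^{-n-1}$, uniformly in $R$. By interior Schauder estimates, a subsequence converges as $R\to\infty$ to a solution in $X_\perp$.

Suppose that $\Pi F=F$. Put $b=r^{1-n}-\frac14r^{1/2-n}$. By \eqref{e:power} we have $-\Delta b\geq\frac18(n-\frac12)r^{-\nu}$. The same argument gives a solution $u=\Pi u\in C^2_{n-1}$, and $\nabla_M^*\nabla_Mu=\eps^2F\in C^0_\nu$.

It remains to improve the decay of the derivatives of $u$. Fix bases of $\cV$ and $Z$. Then $u$ is a finite collection of invariant tensors on $M$ of rank at most two, and we collect their radial coefficients in a vector $\vec u(s)$. For $r\geq2$ we have $A,B=O(1/s)$, and the equation reads
\[
-\vec u\,''-H\vec u\,'+Q\vec u=\eps^2\vec F,
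\]
where the entries of the matrix $Q$ are quadratic forms in $(A,B)$. On an interval $[S,2S]$ we combine this equation with the interpolation inequality
\[
\sup|\vec u\,'|\leq\eta S\sup|\vec u\,''|+C_\eta S^{-1}\sup|\vec u|,
\]
for a small fixed $\eta$. The result is $\vec u\,'=O(r^{-n})$ and $\vec u\,''=O(r^{-n-1})$. The equation then gives the same bound for the local H\"older norm of $\vec u\,''$. The components of $\nabla_Mu$ are linear combinations of $\vec u\,'$, $A\vec u$ and $B\vec u$. By \eqref{e:AB}, those of $\nabla_M^2u$ are combinations of $\vec u\,''$, $A\vec u\,'$, $B\vec u\,'$, and $\vec u$ times quadratic forms in $(A,B)$. Hence $u\in X_0$.
\end{proof}

\subsection{Localization of the kernel of $\LL_\eps$}

We have $\LL_\eps=\mathbb{A}_\eps-2\eps^{-2}\mathring R_M$. The curvature term maps $X$ boundedly into $C^2_{2n}$. Since $2n>\nu$, this space embeds compactly in $C^0_\nu\subset Y$. By Lemma~\ref{l:iso}, $\LL_\eps:X\to Y$ is Fredholm of index zero.

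Suppose that $h\in X$ and $\LL_\eps h=0$. Expand the three components of $h$ in the eigenfunctions, eigenforms and eigentensors of $L_K$. A coefficient $u$ that belongs to an eigenvalue $\mu\geq0$ is an invariant tensor on $M$. It tends to zero at infinity and solves $L_Mu=-\eps^2\mu u$. In the second and third components $L_M=\nabla_M^*\nabla_M$, so $|u|^2$ is subharmonic and $u=0$. In the first component $\mu$ is an eigenvalue of $-\Delta_\gamma$. By Proposition~\ref{p:profile}, $u$ vanishes unless $\eps^2\mu=\lambda_n$, in which case $u\in\RR\psi$. Conversely, each pearling mode with $\beta>0$ lies in $X_\perp$ and satisfies \eqref{e:tensor}. This proves the following statement.

\begin{prop}\label{p:kernel}
For every $\eps>0$ the operator $\LL_\eps:X\to Y$ is Fredholm of index zero, and
\[
\ker\LL_\eps=\{\Theta\psi:\ -\eps^2\Delta_\gamma\Theta=\lambda_n\Theta\}.
\]
\end{prop}

\section{Pearled black branes}\label{s:nonlin}

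\subsection{Bounds on the nonlinear terms}

\begin{prop}\label{p:smooth}
For every $\eps_*>0$ the map $\cF$ is smooth from a neighborhood of $(\eps_*,0)$ in $\RR\times X$ to $Y$. Moreover $\cF(\eps,0)=0$ and $D_v\cF(\eps,0)=\LL_\eps$.
\end{prop}

\begin{proof}
We suppress the smooth dependence on $\eps$. Write $v=u+w\in X_0\oplus X_\perp$ and $U=\cD(u)$, so that $\cD(v)=U+w$. With $\cN(h)=\cE(h)-\LL_\eps h$ we have
\begin{equation}\label{e:F}
\cF(v)=\LL_\eps w+\big(\cN(U+w)-\cN(U)\big)+\cE(U).
\end{equation}
By \eqref{e:form}, $\cN$ is a smooth function of the $2$-jet of $h$ that vanishes to second order at zero. By Taylor's formula, each term in the middle difference contains one factor from the $2$-jet of $w$, which lies in $C^0_{n+1}$. It also contains a factor from the $2$-jet of $U$ or $w$, which lies in $C^0_{n-1}$. The difference therefore lies in $C^0_{2n}$.

The restriction of $U$ to $\{x\}\times K$ is a smooth function of $u(x)\in\cZ_x$. Sorting the terms of \eqref{e:form} by the number of derivatives along $M$ gives
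\begin{equation}\label{e:sort}
\cE(U)=E_0(u)+E_1(u)[\nabla_Mu]+E_2(u)[\nabla_M^2u]+E_3(u)[\nabla_Mu,\nabla_Mu].
\end{equation}
An orthonormal frame of $T_xM$ identifies $\cZ_x$ with a fixed finite-dimensional space $\cZ$. The $E_j$ are then smooth functions on a neighborhood of $0$ in $\cZ$, with values in smooth tensor fields along $K$. They do not depend on $x$, and they are unchanged if $M$ is replaced by Euclidean space $\RR^{n+2}$. We claim that
\begin{equation}\label{e:claim}
E_0\equiv0,\qquad E_1(u)=O(|u|),\qquad \Pi E_1(u)=O(|u|^2).
\end{equation}
To prove this we work on $\RR^{n+2}\times K$, with no symmetry imposed on $u$.

Let $u=u^0$ be constant, with third component $k$. The corresponding metric has the form
\[
g^0=g_{ab}\,dx^adx^b+2\,dx^a\,\omega_a+\gamma_k ,
\]
with constants $g_{ab}$ and $\gamma$-parallel forms $\omega_a$. Let $\nabla^0$ be the product of the flat connection with the connection of $\gamma_k$. By Lemma~\ref{l:moduli} we have $\nabla^0g^0=0$. So $\nabla^0$ is the Levi-Civita connection of $g^0$, and $g^0$ is Ricci-flat. The same lemma gives $\cB\cD(u^0)=0$. Hence $E_0\equiv0$. Linearizing \eqref{e:sort} at $u=0$ now gives
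\[
E_1(0)[\partial u]+E_2(0)[\partial^2u]=-\eps^{-2}\Delta_xu ,
\]
so $E_1(0)=0$.

For the last part of \eqref{e:claim}, insert $h=\cD(u)$ in the action \eqref{e:action} and integrate over $K$. The resulting Lagrangian on $\RR^{n+2}$ has the form
\[
\ell=\ell_0(u)+\ell_1(u)[\partial u]+\ell_2(u)[\partial^2u]+\ell_3(u)[\partial u,\partial u].
\]
We have $\ell_0=0$ by the preceding paragraph. To compute $\ell_1(u^0)[z]$, take $u=u^0+\eta\,x^az_a$ with $z_a\in\cZ$, differentiate at $\eta=0$, and set $x=0$. The variation of the metric is $\dot g=x^a\,\cD'(u^0)z_a$. The gauge term contributes nothing, because $\cB\cD(u^0)=0$. Since $g^0$ is Ricci-flat, the other term contributes
\[
-2\big(\dv_{g^0}\dv_{g^0}\dot g-\Delta_{g^0}\tr_{g^0}\dot g\big)\,dv_{g^0}.
\]
At $x=0$ the expression in parentheses is a contraction of the tensors $\nabla^0(\cD'(u^0)z_a)$ with $\nabla^0$-parallel tensors. It is therefore a $\gamma_k$-divergence on $K$. Also $dv_{g^0}$ is a constant multiple of $dx\,dv_{\gamma_k}$. So the integral over $K$ vanishes, and $\ell_1=0$.

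Consequently every term in the Euler-Lagrange expression of $\ell$ contains exactly two $x$-derivatives. By the chain rule, and up to a constant factor, this expression is the linear form
\[
\dot u\mapsto\int_K\big\langle\widehat\cE(\cD(u)),\cD'(u)\dot u\big\rangle_{g_\eps}dv_\gamma,\qquad \dot u\in\cZ .
\]
Its part with one $x$-derivative must vanish, so that
\[
\int_K\big\langle\widehat{E_1(u)[z]},\cD'(u)\dot u\big\rangle_{g_\eps}dv_\gamma=0\qquad\text{for all }z\text{ and }\dot u .
\]
Now $\cD'(u)\dot u=\dot u+O(|u||\dot u|)$ and $E_1(u)=O(|u|)$. It follows that $\Pi\widehat{E_1(u)[z]}=O(|u|^2|z|)$. Since $h\mapsto\widehat h$ is invertible and commutes with $\Pi$, this proves \eqref{e:claim}.

We return to $M\times K$. There $E_2(0)[\nabla_M^2u]=\LL_\eps u$, and so
\[
\cE(U)-\LL_\eps u=E_1(u)[\nabla_Mu]+\big(E_2(u)-E_2(0)\big)[\nabla_M^2u]+E_3(u)[\nabla_Mu,\nabla_Mu].
\]
The last two terms lie in $C^0_{2n}$. By \eqref{e:claim} the first term lies in $C^0_{2n-1}\subset C^0_{n+1}$, and its image under $\Pi$ lies in $C^0_{3n-2}\subset C^0_{2n}$. Since $2n>\nu$, all terms of \eqref{e:F} lie in $Y$.

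In each of these estimates, Taylor's formula expresses the term as a product of at least two weighted factors with a coefficient. The coefficient is a smooth function of $\eps$ and of fields in $C^0_0$. Such products and compositions are smooth maps of H\"older spaces. This proves that $\cF$ is smooth and that $\cF(\eps,v)=\LL_\eps v+O(\|v\|_X^2)$.
\end{proof}

\subsection{Reduction to the pearling modes}

Fix an eigenvalue $\beta>0$ of $-\Delta_\gamma$, with orthonormal eigenfunctions $\Theta_1,\dots,\Theta_m$ spanning its eigenspace. Put $\eps_*=\sqrt{\lambda_n/\beta}$. Near $\eps_*$ we replace $\eps$ by the detuning parameter
\[
t=\beta-\eps^{-2}\lambda_n .
\]
The pearling modes $\varphi_i=\Theta_i\psi$ are orthonormal for the $L^2$ inner product $(\cdot,\cdot)$ of $g_1$. They decay exponentially, so $Ph=\sum_i(h,\varphi_i)\varphi_i$ defines a bounded projection on both $X$ and $Y$. Integration by parts and \eqref{e:tensor} give $P\LL_\eps=\LL_\eps P=tP$. With respect to $P$ and $I-P$, the linearization thus has the block form
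\begin{equation}\label{e:block}
\LL_\eps=\begin{bmatrix}tI_m&0\\0&\LL_\eps^\perp\end{bmatrix}.
\end{equation}
By Proposition~\ref{p:kernel}, $\LL_{\eps_*}^\perp$ is injective and has index zero, so it is an isomorphism.

We apply the implicit function theorem to the equation $(I-P)\cF=0$. For small $(t,a)\in\RR\times\RR^m$ it has a unique small solution of the form
\begin{equation}\label{e:v}
v(t,a)=\sum_ia_i\varphi_i+v^\perp(t,a),\qquad Pv^\perp=0,
\end{equation}
and this solution is smooth in $(t,a)$. By \eqref{e:block} we have $\|v^\perp\|_X=O(|a|^2)$ and
\begin{equation}\label{e:red}
\cF(\eps,v(t,a))=\sum_iF_i(t,a)\varphi_i,\qquad F(t,a)=ta+O(|a|^2).
\end{equation}

\begin{lemma}\label{l:grad}
There is a smooth function $S(t,a)=\frac12t|a|^2+O(|a|^3)$ such that $F=\nabla_aS$.
\end{lemma}

\begin{proof}
It suffices to show that the matrix $\partial_jF_i=\partial F_i/\partial a_j$ is symmetric. Let $h=\cD(v(t,a))$, let $\dot h_j=\partial h/\partial a_j$, and let $T=D_h\widehat\cE(\eps,h)$. The dressing changes only the third component in \eqref{e:split}, while $\varphi_i$ lies in the first. Hence $(\dot h_j,\varphi_i)=\delta_{ij}$. Since $\varphi_i$ is trace-free, differentiating \eqref{e:red} gives $T\dot h_j=\sum_i(\partial_jF_i)\varphi_i$. It follows that
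\begin{equation}\label{e:hess}
\int_N\langle T\dot h_j,\dot h_i\rangle_{g_\eps}dv_{g_\eps}=\eps^{n-2}\,\partial_jF_i .
\end{equation}

The operator $T$ is the second variation of \eqref{e:action}. It is therefore symmetric on $C^2$ tensors when one of them has compact support. Let $\chi_R=\chi(r/R)$, where $\chi$ is a smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\begin{equation}\label{e:comm}
\int_N\chi_R\Big(\langle T\dot h_j,\dot h_i\rangle-\langle\dot h_j,T\dot h_i\rangle\Big)=\int_N\big\langle\dot h_j,[T,\chi_R]\dot h_i\big\rangle .
\end{equation}
By \eqref{e:D}, the tensors $h$, $\nabla h$, $\dot h_i$ and $\nabla\dot h_i$ are $O(r^{1-n})$, and $\nabla_M\dot h_i=O(r^{-n})$. The commutator $[\LL_\eps,\chi_R]$ involves no derivatives along $K$, so
\[
|[\LL_\eps,\chi_R]\dot h_i|\leq CR^{-1}|\nabla_M\dot h_i|+CR^{-2}|\dot h_i|\leq CR^{-n-1}.
\]
By \eqref{e:form}, the remaining terms of $[T,\chi_R]\dot h_i$ carry a factor $h$ or $\nabla h$. They are $O(R^{1-2n})$, which is also $O(R^{-n-1})$. The region $\{R\leq r\leq2R\}$ has volume $O(R^{n+1})$. So the right side of \eqref{e:comm} is $O(R^{1-n})$. Letting $R\to\infty$ shows that \eqref{e:hess} is symmetric in $i$ and $j$.
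\end{proof}

\subsection{Solution of the reduced equation and the shape of the horizon}

Write $a=\sigma\theta$ with $\theta\in S^{m-1}$. By \eqref{e:red}, the function $\sigma^{-1}\theta\cdot F(t,\sigma\theta)=t+O(\sigma)$ extends smoothly to $\sigma=0$. Hence there is a smooth function $t=t(\sigma,\theta)=O(\sigma)$ such that
\begin{equation}\label{e:radial}
\theta\cdot F(t(\sigma,\theta),\sigma\theta)=0 .
\end{equation}
By Lemma~\ref{l:grad}, $(\partial_tS)(t(\sigma,\theta),\sigma\theta)$ equals $\frac12\sigma^2$ times a smooth function of the form $1+O(\sigma)$. For small $\rho>0$ the constraint
\[
(\partial_tS)(t(\sigma,\theta),\sigma\theta)=\tfrac12\rho^2
\]
therefore determines $\sigma=\rho+O(\rho^2)$ as a smooth function of $\theta$.

With $\rho$ fixed, both $t$ and $a$ are now functions of $\theta$. Define $J(\theta)=S(t,a)-\frac12\rho^2t$. The constraint and \eqref{e:radial} give
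\[
dJ=F\cdot da+\left(\partial_tS-\tfrac12\rho^2\right)dt=\sigma\,F\cdot d\theta .
\]
At a maximum or minimum point of $J$, the vector $F$ is thus orthogonal to $T_\theta S^{m-1}$. By \eqref{e:radial} it is also orthogonal to $\theta$, so $F=0$. This happens for at least two values of $\theta$, also when $m=1$. For such a value put $\Theta=\sum_i\theta_i\Theta_i$. By Lemma~\ref{l:gauge} the metric $g=g_\eps+\cD(v(t,a))$ is Ricci-flat. By \eqref{e:D} and \eqref{e:v} it satisfies
\begin{equation}\label{e:exp}
|\eps-\eps_*|\leq C\rho,\qquad \|g-g_\eps-\rho\,\Theta\psi\|_{2,n-1}\leq C\rho^2 .
\end{equation}

Up to an error $O(\rho^2)$ in $C^2$, the metric induced on $\cH$ is the warped product $R^2g_{S^n}+\gamma$ with $R^2=\eps^2+\rho c_n\Theta$. This warped product has scalar curvature
\[
\frac{n(n-1)(1-|\nabla R|^2)}{R^2}-\frac{2n\,\Delta_\gamma R}{R}.
\]
Expanding in $\rho$ and using $\eps^2\beta=\lambda_n+O(\rho)$, we obtain
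\begin{equation}\label{e:scal}
\Scal_\cH=\frac{n(n-1)}{\eps^2}-\frac{n\,c_n\,(n-1-\lambda_n)}{\eps_*^4}\,\rho\,\Theta+O(\rho^2).
\end{equation}
The coefficient of $\rho\Theta$ is non-zero by Proposition~\ref{p:profile}. The function $\Theta$ has mean zero and unit norm, and it lies in a fixed finite-dimensional space. Its oscillation is therefore bounded above and below by positive constants. So the oscillation of $\Scal_\cH$ is comparable to $\rho$, and $g$ is non-uniform.

Suppose now that $K=\RR/L\mathbb{Z}$ and $\beta=(2\pi/L)^2$. Then $m=2$, and we take $\Theta_1=\sqrt{2/L}\cos(2\pi y/L)$. The dressing is the identity, so $\cF$ is equivariant under the isometries of $K$. These act on $a\in\RR^2$ as the full orthogonal group. By the uniqueness in \eqref{e:v}, $F$ is equivariant as well. Using the two coordinate reflections, we see that $F_2(t,\rho,0)=0$ and that $F_1(t,\rho,0)$ is odd in $\rho$. Thus $F_1(t,\rho,0)/\rho=t+O(\rho^2)$ is smooth. The implicit function theorem gives a smooth curve of zeros $t(\rho)=O(\rho^2)$. Together with Lemma~\ref{l:gauge}, \eqref{e:exp} and \eqref{e:scal}, this proves Theorem~\ref{t:string}.

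Finally, suppose that $\eps_*>0$ and that $\lambda_n/\eps_*^2$ is not an eigenvalue of $-\Delta_\gamma$. Then $\LL_{\eps_*}$ is an isomorphism by Proposition~\ref{p:kernel}, and the implicit function theorem applies directly to $\cF$. We collect these conclusions in a statement that contains Theorem~\ref{t:brane}.

\begin{theo}\label{t:full}
Let $n\geq2$, let $(K,\gamma)$ be admissible, and let $\eps_*>0$. Solutions of $\cF(\eps,v)=0$ with $v\neq0$ accumulate at $(\eps_*,0)$ in $\RR\times X$ if and only if $\beta=\lambda_n/\eps_*^2$ is an eigenvalue of $-\Delta_\gamma$.

In that case, for every sufficiently small $\rho>0$ there are at least two solutions for which $g=g_\eps+\cD(v)$ satisfies \eqref{e:exp} with a normalized $\beta$-eigenfunction $\Theta$. Each such $g$ is a smooth, complete, $G$-invariant Ricci-flat metric, and the scalar curvature of its horizon is the non-constant function \eqref{e:scal}. As $\rho\to0$, these metrics realize infinitely many pairwise non-isometric horizons.
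\end{theo}

\section{Conclusion}

A uniform black brane over an admissible internal space pearls at each of the infinitely many radii $\sqrt{\lambda_n/\beta}$, where $\beta$ runs over the positive spectrum of $-\Delta_\gamma$. The cross-section contributes the single number $\lambda_n$, and the internal space contributes only its spectrum. The existence of non-uniform solutions does not depend on the curvature of $K$, on its moduli, or on the multiplicity of $\beta$. The circle gives non-uniform black strings in all spacetime dimensions from five on. Taking $n=2$ and a Calabi-Yau threefold gives non-uniform static black holes in ten dimensions.

The results are local. The absence of bifurcation at other radii is proved only for $G$-invariant perturbations in the gauge and function space of Section~\ref{s:coord}. We have not determined the direction of the branch, which according to the computations of \cite{So} changes with the dimension. Nor have we addressed the dynamical stability of the new black holes. Numerical work suggests that the string branch continues until the waist of the horizon shrinks to zero. A proof of this would need a priori estimates far from the uniform string, which the present method does not supply.

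\end{document}
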